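\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Failure of nonlinear saturation \\ for Rayleigh--B\'enard convection \\ in an infinite layer}
\author{Claude}
\date{Autonomous unpublished manuscript}

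\begin{document}
\maketitle

\begin{abstract}
We study the Boussinesq equations in a three-dimensional fluid layer between rigid plates, heated from below. We show that the convective instability does not saturate in the maximum norm. For every supercritical Rayleigh number and every finite Prandtl number, there are arbitrarily small finite energy perturbations of the conduction state which come close, on arbitrarily large regions, to plane Poiseuille flow of any prescribed Reynolds number. Generic finite energy solutions are unbounded, and the maximal velocity on the attractor of a periodic cell tends to infinity with the periods. The proof iterates a multiple scaling approximation in which weak convection patterns are coupled to the large scale mean flow.
\end{abstract}

\section{Introduction}

We consider the Boussinesq equations for the deviation $w=(u,\theta)$ from the conduction state in the layer $\Omega=\R^2\times(0,1)$, namely
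\begin{eqnarray}
\partial_t u+(u\cdot\nabla)u+\nabla p&=&\Delta u+\rho\theta e_3,\qquad \nabla\cdot u=0,\label{b1}\\
\partial_t\theta+u\cdot\nabla\theta&=&\kappa\Delta\theta+\rho u_3,\label{b2}
\end{eqnarray}
with $w=0$ at $z=0$ and $z=1$. Here $x\in\R^2$ is the horizontal and $z$ the vertical variable, and $u=(u_h,u_3)$ with $u_h=(u_1,u_2)$. The coefficients are $\kappa=1/\Pra$ and $\rho=(\Ra/\Pra)^{1/2}$, where $\Ra$ is the Rayleigh and $\Pra$ the Prandtl number.

The linearization at $w=0$ has the solutions
$$
e^{\lambda t+i\xi\cdot x}\varphi_\xi(z),\qquad \varphi_\xi=(i\xi W'/\tau,\,W,\,\Theta),\qquad \tau=|\xi|^2>0,
$$
where, with $A=\tau-\partial_z^2$,
\begin{equation}\label{evp}
A(A+\lambda)W=\rho\tau\Theta,\qquad(\kappa A+\lambda)\Theta=\rho W,\qquad W=W'=\Theta=0\ \textrm{ at }z=0,1.
\end{equation}
A positive eigenvalue occurs exactly for $\Ra>\Ra_c\approx1708$, cf. \cite{Ch61}, and below this value all perturbations decay, cf. \cite{Jo65}. Our only assumption is
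\medskip

{\bf (Inst)} $0<\Pra<\infty$, and \eqref{evp} has a positive eigenvalue for some $\tau$, i.e., $\Ra>\Ra_c$.
\medskip

According to weakly nonlinear theory the growth stops at an amplitude of order $(\Ra-\Ra_c)^{1/2}$, cf. \cite{MV58}. In a fixed bounded cell, saturation near onset follows from bifurcation theory, cf. \cite{MW04}, with constants which depend on the cell. For pattern forming systems with one unbounded direction, saturation in the maximum norm was proved in \cite{Sc94,MS95,Sc99} by iterating the Ginzburg--Landau approximation. The paper \cite{Sc99} includes Navier--Stokes problems in infinite cylinders; see \cite[\S10]{SU17} for a survey. In the three-dimensional layer, space-time averages of $|\nabla u|^2$ are bounded independently of the horizontal periods, cf. \cite{DC96}. To our knowledge it has remained open whether small solutions in this layer stay pointwise small, or even bounded, for any $\Ra>\Ra_c$.

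We show that they do not. Our result is formulated with the parallel flows $w=(V(z,t),0,0,0)$, where
\begin{equation}\label{shear}
\partial_tV=\partial_z^2V+G(t),\qquad V|_{z=0,1}=0.
\end{equation}
These solve \eqref{b1}-\eqref{b2} with $p=-G(t)x_1$, so they are driven by an external pressure gradient. It turns out that convection can supply any such gradient locally.

\begin{theorem}\label{thmain}
Assume {\bf (Inst)}. Then there is a $\sigma>0$ with the following property. Let $G:(-\infty,0]\to\R$ be continuous with compact support, let $V$ be the solution of \eqref{shear} which starts from rest, and let $R,\delta>0$.

a) There is a smooth solution $w$ of \eqref{b1}-\eqref{b2} on $\Omega\times(-\infty,0]$, with $\|w(t)\|_{H^m}\le C_me^{\sigma t}$ for all $m\ge0$, such that
\begin{equation}\label{close}
|w(x,z,t)-(V(z,t),0,0,0)|\le\delta\qquad\textrm{for }|x|\le R,\ z\in[0,1],\ t\le0.
\end{equation}

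b) There is an $L_0$ such that for all $L_1,L_2\ge L_0$ the same holds for a solution $(w,p)$ which is $L_j$-periodic in $x_j$, the norms being taken over one cell.
\end{theorem}

\begin{example}\label{expois}
Let $U>0$, and take $0\le G\le8U$ with $G=8U$ on a long interval $[-T_1,0]$. Then $V=4Uz(1-z)+\cO(Ue^{-\pi^2(t+T_1)})$. We use $w(t)$, for $t$ sufficiently negative, as initial condition. This gives, for all $U,R,T,\delta>0$ and $m\geq 0$, an initial condition of size at most $\delta$ in $H^m(\Omega)$ whose smooth solution is later $\delta$-close to the Poiseuille flow $4Uz(1-z)e_1$, on $|x|\le R$ and for a time span $T$. The Reynolds number $U$ is arbitrary, however small $\Ra-\Ra_c$ may be.
\end{example}

\begin{remark}
The solutions in b) lie on the unstable manifold of the conduction state, and so on the (weak) global attractor of the periodic problem, cf. \cite{FMT87}. Thus, for fixed $\Ra>\Ra_c$, the supremum of $\|u\|_{L^\infty}$ over the attractor tends to infinity as $L_1,L_2\to\infty$.
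\end{remark}

Unboundedness is typical in the sense of Baire. Let $\mathcal V=\{w\in H^1_0(\Omega)^4:\nabla\cdot u=0\}$. Every $w_0\in\mathcal V$ generates a unique strong solution on a maximal interval $[0,T^*)$.

\begin{theorem}\label{thgen}
Assume {\bf (Inst)}. Then $\sup_{0<t<T^*}\|u(t)\|_{L^\infty}=\infty$ for all initial conditions in a dense $G_\delta$-subset of $\mathcal V$. More precisely, for these initial conditions $\limsup_{t\to T^*}\|u(t)\|_{L^\infty}=\infty$.
\end{theorem}

\begin{remark}
The mechanism rests on conservation of mass, which makes the flux $\int_0^1u_h\,dz$ divergence free and so couples distant regions through the pressure. The proof has three parts. {\bf (APP)}: a parallel flow $V$, perturbed by a slowly modulated weak pattern, is changed locally into another parallel flow $V'$, and finitely many such steps can be nested in one exact solution. {\bf (SEED)}: resonant quartets of unstable modes turn $V=0$ into a small $V'\ne0$. {\bf (AMP)}: longitudinal rolls exert a drag, and by arranging them in stripes a small flow can be amplified and shaped at will.
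\end{remark}

\begin{remark}
Several ideas come from earlier work. The mean flow of modulated convection patterns was described formally in \cite{SZ81,Cr83,NPS90}. The passive transport of a parallel flow by longitudinal rolls is classical, cf. \cite{CB91}. Rough coefficients are known to produce unbounded fields in elliptic equations, cf. \cite{Me63}, and \cite{Fa03} for constructions with laminates. That lamination generates powers of operators is familiar from the theory of exact relations for composites \cite{GMS00}. Wiener algebras were used for oscillatory limits in \cite{JMR94} and for the Navier--Stokes equations in \cite{GIMM05}. The sine expansion in Appendix \ref{appA} goes back to \cite{Je28}.
\end{remark}

{\bf Plan of the paper.} Section \ref{secprep} rewrites \eqref{b1}-\eqref{b2} as an integral equation for solutions starting at $t=-\infty$. Section \ref{secmean} introduces the mean flow system and states the approximation theorem, whose proof is in Appendix \ref{appB}. Section \ref{secana} analyzes the mean flow system, using a coefficient computed in Appendix \ref{appC}. Theorems \ref{thmain} and \ref{thgen} are proved in Section \ref{secres}, and their scope is discussed in Section \ref{secdisc}. Appendix \ref{appA} contains the linear theory.
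\medskip

{\bf Notation.} A prime on a function of $z$ denotes $\partial_z$. We set $\T=\R/2\pi\Z$ and $q^\perp=(-q_2,q_1)$. Mean values are denoted by $\langle\cdot\rangle$, with the variables as index. Horizontal vectors $e\in\C^2$ are identified with $(e,0,0)\in\C^4$. We use
$$
v_\mu(z)=\frac1\mu\Big(1-\frac{\cosh(\sqrt\mu\,(z-1/2))}{\cosh(\sqrt\mu/2)}\Big),\qquad Q_\mu=\int_0^1v_\mu\,dz,\qquad V_\mu=e^{\mu t}v_\mu .
$$
Thus $\mu v_\mu-v_\mu''=1$, and $V_\mu$ solves \eqref{shear} with $G=e^{\mu t}$. For functions of $z$, even and odd refer to the reflection at $z=1/2$.

\section{Some preparations}\label{secprep}

\subsection{The linearized problem}

For $r\ge0$ and a unit vector $n\in\R^2$ let
$$
H_{r,n}=\{(n\psi'+n^\perp b,\,-ir\psi,\,\theta):\ \psi\in H^1_0(0,1),\ b,\theta\in L^2(0,1)\}\subset L^2(0,1)^4 ,
$$
with orthogonal projection $P_{r,n}$. Let $-L_{r,n}$ be the self-adjoint operator in $H_{r,n}$ defined by the form
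$$
\mathfrak a_r(w)=\int_0^1|u'|^2+r^2|u|^2+\kappa|\theta'|^2+\kappa r^2|\theta|^2-2\rho\,\textrm{Re}(u_3\overline\theta)\,dz
$$
on $H_{r,n}\cap H^1_0$. We set $S_{r,n}(t)=e^{tL_{r,n}}P_{r,n}$ and $R_{r,n}(\mu)=(\mu-L_{r,n})^{-1}P_{r,n}$.

For $\xi=rn\ne0$ this is the linearization of \eqref{b1}-\eqref{b2} at the wave vector $\xi$, and we write $L_\xi$, $S_\xi$, $R_\xi$. For $\xi=0$ we define $S_0(t)$ in the same way from $\mathfrak a_0$ on the space $\{u_3=0\}$. It consists of heat semigroups and describes the horizontal mean when there is no mean pressure gradient. It differs from $S_{0,n}(t)$, which carries the constraint $\int_0^1n\cdot u_h\,dz=0$.

\begin{lemma}\label{lemspec}
Problem \eqref{evp} has a branch $\tau\mapsto(\lambda(\tau),W_\tau,\Theta_\tau)\in\R\times H^3\times H^3$ of real, smooth, even solutions, analytic on $(0,\infty)$, with the following properties.

i) If $L_\xi$ has a positive eigenvalue, then its largest eigenvalue is $\lambda(|\xi|^2)$. Moreover, $\lambda(\tau)<0$ for small $\tau$, and $\lambda(\tau)=-\min(1,\kappa)\tau+\cO(1)$.

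ii) $W_\tau>0$ in $(0,1)$, $W_\tau''(0)>0$, $|W_\tau'|\le2\pi$, and $\int_0^1W_\tau'W_{\tilde\tau}'\,dz\ge\pi^2/2$ for all $\tau,\tilde\tau$.
\end{lemma}
\noindent{\bf Proof.} See Appendix \ref{appA}. \qed
\medskip

We write $\lambda_\xi=\lambda(|\xi|^2)$ and fix
$$
\Lambda=\max_\tau\lambda(\tau)>0,\qquad\sigma=2\Lambda/3,\qquad\cU=\{\xi\ne0:\lambda_\xi>\sigma\}.
$$
Then $L_{r,n}\le\Lambda<2\sigma$ for all $r\geq 0$ and $n$.

\subsection{Solutions starting at $t=-\infty$}

For $\alpha\ge\sigma$ let $E_\alpha$ be the space of continuous scalar or vector valued functions $f$ on $[0,1]\times(-\infty,0]$ with $\|f\|_\alpha=\sup e^{-\alpha t}|f(z,t)|<\infty$. For $F=(F_1,F_2,F_3)$ with $F_j(z,t)\in\C^4$ we set $\dv_\xi F=i\xi_1F_1+i\xi_2F_2+F_3'$ and
$$
(\cK_{r,n}F)(t)=-\int_{-\infty}^tS_{r,n}(t-s)\dv_{rn}F(s)\,ds .
$$
The operators $\cK_\xi$, including $\cK_0$, are defined in the same way with $S_\xi$.

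\begin{lemma}\label{lemK}
For $\alpha\ge2\sigma$ these operators are bounded in $E_\alpha$ by $C\alpha^{-1/4}$, uniformly in $r$ and $n$. The map $(r,n)\mapsto\cK_{r,n}$ is norm continuous for $r\ge0$. There is a real operator $\beta$ on scalar functions, with the same bound, such that
\begin{equation}\label{beta1}
\cK_{0,n}F=\cK_0F+\beta(n\cdot F_3)\,n .
\end{equation}
For $\mu\ge2\sigma$ and $f=f(z)$ it satisfies
\begin{equation}\label{beta2}
\beta(e^{\mu t}f)=-\Big(Q_\mu^{-1}\int_0^1v_\mu'f\,dz\Big)V_\mu .
\end{equation}
\end{lemma}
\noindent{\bf Proof.} See Appendix \ref{appA}. \qed
\medskip

Let $\cX_\alpha=\cX_\alpha^{ap}\oplus\cX_\alpha^{loc}$ be the space of real fields
$$
w(x)=\sum_{k\in\R^2}w_ke^{ik\cdot x}+\int_{\R^2}\widehat w(\xi)e^{i\xi\cdot x}d\xi,\qquad\|w\|_\alpha=\sum_k\|w_k\|_\alpha+\int\|\widehat w(\xi)\|_\alpha\,d\xi<\infty ,
$$
where the integral is a Bochner integral in $E_\alpha$. The index is dropped if $\alpha=\sigma$. Let $\cK$ be the Fourier multiplier with symbol $\cK_\xi$. With $u\otimes\widetilde w=(u_1\widetilde w,u_2\widetilde w,u_3\widetilde w)$ we define
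$$
B(w,\widetilde w)=\tfrac12\cK(u\otimes\widetilde w+\widetilde u\otimes w).
$$
This map commutes with horizontal translations, rotations and reflections. It takes values in $\cX^{loc}$ if one argument lies in $\cX^{loc}$. Lemma \ref{lemK} gives
\begin{equation}\label{Best}
\|B(w,\widetilde w)\|_{\alpha+\sigma}\le C\alpha^{-1/4}\|w\|_\sigma\|\widetilde w\|_\alpha\qquad(\alpha\ge\sigma).
\end{equation}

\begin{lemma}\label{leminv}
i) For every $w\in\cX$ the operator $I-2B(w,\cdot)$ is invertible in $\cX$, with a bound depending only on $\|w\|$.

ii) For $f\in\cX$ the equation $w=f+B(w,w)$ has at most one solution. For small $f$ a solution exists and depends analytically on $f$.

iii) For every $K$ there are $\varepsilon_K,C_K>0$ with the following property. If $\|\widetilde w\|\le K$ and $\mathrm{Res}=f+B(\widetilde w,\widetilde w)-\widetilde w$ satisfies $\|\mathrm{Res}\|\le\varepsilon_K$, then the solution $w$ exists and $\|w-\widetilde w\|\le C_K\|\mathrm{Res}\|$.
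\end{lemma}
\noindent{\bf Proof.} Since $\|\cdot\|_\sigma\le\|\cdot\|_\alpha$, iterating \eqref{Best} gives $\|B(w,\cdot)^j\|\le(C\|w\|)^j(j!)^{-1/4}$. Hence the Neumann series converges, which proves i). Two solutions satisfy $w-\widetilde w=B(w+\widetilde w,w-\widetilde w)$, and so they coincide. The rest of ii) is the implicit function theorem. For iii), apply the contraction principle to $h=(I-2B(\widetilde w,\cdot))^{-1}(\mathrm{Res}+B(h,h))$, where $h=w-\widetilde w$. \qed
\medskip

Three kinds of data $f$ will be used.
\begin{itemize}
\item A {\it parallel flow} is a real scalar function $V\in E_\sigma$, identified with $Ve_1\in\cX^{ap}$. These form a Banach space $\cS$, and $B(V,V)=0$.
\item A {\it pattern} is a real finite sum $\phi=\sum_{k\in\cU}c_ke^{\lambda_kt+ik\cdot x}\varphi_k$ which is invariant under the reflection $(x_2,u_2)\mapsto(-x_2,-u_2)$.
\item A {\it wave packet} is a real field $\int c(\xi)e^{\lambda_\xi t+i\xi\cdot x}\varphi_\xi\,d\xi$, where $c$ is continuous with compact support in $\cU$.
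\end{itemize}

\section{The mean flow system}\label{secmean}

We perturb a parallel flow $V$ by a pattern $\phi$ with a slowly varying amplitude $a(X,Y)$, where
\begin{equation}\label{scales}
X=(\eta^4x_1,\eta^3x_2)\in\R^2,\qquad Y=(\eta^2x_1,\eta x_2)\in\T^2,\qquad0<\eta\ll1.
\end{equation}
The dependence on $Y$ describes two nested families of stripes, and the dependence on $X$ localizes them. As $\eta\to0$ we obtain the {\it mean flow system}
\begin{eqnarray}
\Psi&=&\widetilde V+a\phi+B(\Psi,\Psi),\label{mf1}\\
\widetilde V&=&V+\langle F\rangle_{Y_2}-\langle F\rangle_{Y_1,Y_2},\qquad F=\beta\langle u_3u_1\rangle_x ,\label{mf2}
\end{eqnarray}
for $\Psi(X,Y)=(u,\theta)\in\cX^{ap}$ and $\widetilde V(X,Y_1)\in\cS$. Equation \eqref{mf1} is the Boussinesq system with frozen slow variables and a mean pressure gradient. Equation \eqref{mf2} adjusts this gradient so that the flux in the $x_1$-direction, averaged over $Y_2$, does not depend on $Y_1$.

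\begin{definition}\label{defsucc}
Let $\phi$ be a pattern, and let $a\in C_0^\infty(\R^2\times\T^2,\R)$ satisfy $a(0,0)=0$. Suppose that \eqref{mf1}-\eqref{mf2} has a solution which is smooth in $(X,Y)$ and satisfies $\Psi=\widetilde V=V$ for large $|X|$. Then $V'=\widetilde V(0,0)$ is called a {\it successor} of $V$. We denote by $\cG$ the closure in $\cS$ of the set of parallel flows obtained from $0$ by passing finitely often to a successor.
\end{definition}

By Lemma \ref{leminv} ii) we have $\Psi(0,0)=V'$. So near $x=0$ the flow is again parallel, and the construction can be repeated there on shorter scales. The following relation keeps track of this.

\begin{definition}
For $V,V_*\in\cS$ we write $V\rightsquigarrow V_*$ if for all $R,\delta>0$ there are a wave packet $\phi$ and a solution $w\in V+\cX^{loc}$ of $w=V+\phi+B(w,w)$ with $\|w(x)-V_*\|_\sigma\le\delta$ for $|x|\le R$.
\end{definition}

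Our approximation theorem needs no smallness assumption on the flows involved.

\begin{theorem}\label{thapp}
If $V'$ is a successor of $V$ and $V'\rightsquigarrow V_*$, then $V\rightsquigarrow V_*$.
\end{theorem}
\noindent{\bf Proof.} See Appendix \ref{appB}. \qed

\section{Analysis of the mean flow system}\label{secana}

\subsection{Creation of a mean flow}

A single family of rolls drives no net flux. Suitable quartets of modes do.

\begin{theorem}\label{thflux}
There are a pattern $\phi$, a $\mu>4\sigma$ and a $c_0\ne0$ such that for small $s\in\R$ the solution of $w=s\phi+B(w,w)$ satisfies $\beta\langle u_3u_1\rangle_x=c_0s^4V_\mu+\cO(s^5)$ in $\cS$.
\end{theorem}
\noindent{\bf Proof.} See Appendix \ref{appC}. \qed

\begin{lemma}\label{lemseed}
There is a $c_*\ne0$ such that for every small $s>0$ the set $\cG$ contains a flow $V^s=s^4(c_*V_\mu+\cO(s))$.
\end{lemma}
\noindent{\bf Proof.} Take $\phi$ from Theorem \ref{thflux}. For small $(\widetilde V,a)\in\cS\times\R$ equation \eqref{mf1} has a solution, and $F=F(\widetilde V,a)$ is analytic. Since $F(\widetilde V,0)=0$, we have
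$$
F(\widetilde V,a)=c_0a^4V_\mu+\cO(|a|^5+|a|\,\|\widetilde V\|).
$$
Put $V=0$ and $a=s\sin Y_1$. The implicit function theorem in $C(\T,\cS)$ gives a solution of \eqref{mf2} which is analytic in $s$, with
$$
\widetilde V(Y_1)=c_0s^4(\sin^4Y_1-3/8)V_\mu+\cO(s^5).
$$
Applied pointwise, the same theorem shows that $\widetilde V(Y_1)$ is an analytic function of $s\sin Y_1$ and $\langle F\rangle_{Y_1}$. Hence it is smooth in $(s,Y_1)$. Finally we replace $s$ by $s\chi(X)$, where $\chi\in C_0^\infty(\R^2,[0,1])$ and $\chi(0)=1$. This gives a successor of $0$ of the required form, with $c_*=-3c_0/8$. \qed

\subsection{The drag of longitudinal rolls}

Fix $l\in\cU$ parallel to $e_2$, write $\lambda=\lambda_l$ and $W=W_{|l|^2}$, and consider the pattern $\phi=2\,\textrm{Re}(e^{\lambda t+il\cdot x}\varphi_l)$. For small $s$ let $w^s$ solve $w^s=s\phi+B(w^s,w^s)$. It does not depend on $x_1$, and $u^s_1=0$.

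Consider the fields $Ue_1\in\cX^{ap}$ with $U$ independent of $x_1$. They form a closed subspace which is invariant under $B(w^s,\cdot)$ and on which $B$ vanishes. Hence for {\it every} $V\in\cS$ the solution of $w=V+s\phi+B(w,w)$ is
\begin{equation}\label{passive}
w=w^s+Ue_1,\qquad Ue_1=(I-2B(w^s,\cdot))^{-1}V .
\end{equation}
Therefore $Z_sV=\beta\langle u^s_3U\rangle_x$ defines a bounded linear operator $Z_s$ in $\cS$, analytic in $s$.

\begin{lemma}\label{lemD}
We have $Z_s=s^2\cD+\cO(s^3)$. The operator $\cD$ has spectral radius zero, and $\cD V_\nu=d(\nu)V_{\nu+2\lambda}$ with $d(\nu)>0$ for all $\nu\ge\sigma$.
\end{lemma}
\noindent{\bf Proof.} We have $2B(\phi,V)=2b\cos(l\cdot x)e_1$, where
$$
(\partial_t+|l|^2-\partial_z^2)b=-e^{\lambda t}W\partial_zV,\qquad b|_{z=0,1}=0 .
$$
Since $\langle u_3^s\rangle_x=0$, the expansion holds with $\cD V=2\beta(e^{\lambda t}Wb)$. By \eqref{Best} we have $\|\cD V\|_{\alpha+\sigma}\le C\alpha^{-1/4}\|V\|_\alpha$, and so $\|\cD^j\|\le C^j(j!)^{-1/4}$.

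For $V=V_\nu$ we get $b=-e^{(\nu+\lambda)t}b_0$ with $(\nu+\lambda+|l|^2-\partial_z^2)b_0=Wv_\nu'$. Then \eqref{beta2} gives
$$
d(\nu)=2Q_{\nu+2\lambda}^{-1}\int_0^1v_{\nu+2\lambda}'Wb_0\,dz .
$$
The functions $Wv_\nu'$ and $Wv'_{\nu+2\lambda}$ are odd and positive on $(0,1/2)$. By the maximum principle on $(0,1/2)$ the same holds for $b_0$. Thus $d(\nu)>0$. \qed

\subsection{Amplification}

Let $\mathfrak G$ be the set of bounded linear operators in $\cS$ which map $\cG$ into itself. It is closed under products and under norm limits. It contains every bounded linear $T$ for which $TV$ is a successor of $V$ for all $V$.

\begin{lemma}\label{lemamp}
For every real polynomial $P$ with $P(0)=0$ we have $I+P(\cD)\in\mathfrak G$.
\end{lemma}
\noindent{\bf Proof.} i) Choose $s_0>0$ with $\|Z_s\|\le1/4$ for $|s|\le s_0$, and fix $s\in(0,s_0]$. We use the rolls $\phi$ with the amplitude $a=s\chi(X)c_1(Y_1)c_2(Y_2)$. Here $\chi$ is as above, the $c_j$ are smooth with values in $[0,1]$, and $c_2(0)=0$.

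By \eqref{passive} equation \eqref{mf1} is solvable for every $\widetilde V$, and $F=Z_a\widetilde V$. Put $M(X,Y_1)=I-\langle Z_a\rangle_{Y_2}$. Then $\|M^{-1}-I\|\le1/3$, and \eqref{mf2} is solved by
$$
\widetilde V=M^{-1}\langle M^{-1}\rangle_{Y_1}^{-1}V .
$$
This solution is smooth and equals $V$ for large $|X|$. Hence
$$
T=M(0,0)^{-1}\langle M(0,\cdot)^{-1}\rangle_{Y_1}^{-1}\in\mathfrak G .
$$

ii) Let $c_2$ converge a.e. to the indicator function of an arc of relative length $\vartheta\in(0,1)$. Then $M(0,Y_1)\to I-\vartheta Z_{sc_1(Y_1)}$. If next $c_1\to0$ a.e. with $c_1(0)=1$, then $T\to(I-\vartheta Z_s)^{-1}$. If instead $c_1\to1$ a.e. with $c_1(0)=0$, then $T\to I-\vartheta Z_s$. So both operators lie in $\mathfrak G$.

iii) Let $\mathfrak L$ be the set of bounded operators $N$ with $e^{yN}\in\mathfrak G$ for all $y\in\R$. It is closed, and it is a linear space by the Lie product formula. By ii), for small $h$ of either sign,
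$$
I+hZ_s(I-\vartheta Z_s)^{-1}=(I-(\vartheta-h)Z_s)(I-\vartheta Z_s)^{-1}\in\mathfrak G .
$$
We take $h=y/j$, form the $j$-th power and let $j\to\infty$. This shows $Z_s(I-\vartheta Z_s)^{-1}\in\mathfrak L$ for all $\vartheta\in(0,1)$. Expanding in $\vartheta$ gives $Z_s^j\in\mathfrak L$ for all $j\ge1$. Hence $\cD^j=\lim_{s\to0}s^{-2j}Z_s^j\in\mathfrak L$.

iv) The operator $P(\cD)$ has spectral radius zero. So the series for $\log(I+P(\cD))$ converges in norm, and by iii) its sum lies in $\mathfrak L$. Its exponential lies in $\mathfrak G$. \qed

\begin{theorem}\label{thG}
Every flow $V$ as in Theorem \ref{thmain} lies in $\cG$.
\end{theorem}
\noindent{\bf Proof.} Let $P(0)=0$. By Lemmas \ref{lemseed} and \ref{lemamp},
$$
P(\cD)V_\mu=\lim_{s\to0}\big(I+c_*^{-1}s^{-4}P(\cD)\big)V^s\in\cG .
$$
By Lemma \ref{lemD} the set $\cG$ therefore contains every finite sum $\sum_{j\ge1}\alpha_jV_{\mu+2j\lambda}$ with real coefficients.

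Now $e^{-\mu t}G(t)$ is a continuous function of $e^{2\lambda t}\in[0,1]$ which vanishes at $0$. By the Weierstrass theorem, for every $\varepsilon>0$ there are finitely many $\alpha_j$ with
$$
\Big|G(t)-\sum_{j\ge1}\alpha_je^{(\mu+2j\lambda)t}\Big|\le\varepsilon e^{\mu t}\qquad(t\le0).
$$
The maximum principle for \eqref{shear} gives $|V-\sum_j\alpha_jV_{\mu+2j\lambda}|\le\varepsilon e^{\mu t}/\mu$. Since $\cG$ is closed, it contains $V$. \qed

\section{The non-saturation result}\label{secres}

We use the classical theory of strong solutions, cf. \cite{So01,FMT87}, in the following form. Bounded weak solutions in the energy class are strong, and for positive times they are smooth and satisfy the usual smoothing estimates. A strong solution can be continued as long as $\|u\|_{L^\infty}$ stays bounded. Finally, let $\mathcal Z=C([0,T],\mathcal V)\cap L^2((0,T),H^2)$, and consider approximate solutions which are bounded in $\mathcal Z$. If their residuals tend to zero in $L^2((0,T),L^2)$ and their initial errors tend to zero in $\mathcal V$, then the exact solutions eventually exist on $[0,T]$ and the errors tend to zero in $\mathcal Z$.
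\medskip

\noindent{\bf Proof of Theorem \ref{thmain}.} a) Every $V_*\in\cS$ satisfies $V_*\rightsquigarrow V_*$, with $\phi=0$. Applying Theorem \ref{thapp} backwards along a finite chain of successors, and passing to the closure, gives $0\rightsquigarrow V_*$ for all $V_*\in\cG$. By Theorem \ref{thG} there are a wave packet $\phi$ and a solution $w\in\cX^{loc}$ of $w=\phi+B(w,w)$ which satisfies \eqref{close} with $\delta/2$.

We have $w=\sum_{j\geq 0}B(w,\cdot)^j\phi$. By Young's inequality, \eqref{Best} also holds if $\widetilde w$ and $B(w,\widetilde w)$ are measured by the $L^2(\R^2,E_\alpha)$-norm and the $L^2(\R^2,E_{\alpha+\sigma})$-norm of their Fourier transforms. So the series converges in this sense too, and
$$
\|w(t)\|_{L^2}+\|w(t)\|_{L^\infty}\le Ce^{\sigma t}.
$$
Since $\phi$ solves the linearized system, $w$ satisfies the variation of constants formula for \eqref{b1}-\eqref{b2}, with $u\otimes w$ bounded in $L^2$. Thus it is a bounded weak solution in the energy class, and the $H^m$-bounds follow by smoothing.

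b) Let $[\xi]$ be the point of the lattice $\frac{2\pi}{L_1}\Z\times\frac{2\pi}{L_2}\Z$ nearest to $\xi$, and set $I_Lg=\int\widehat g(\xi)e^{i[\xi]\cdot x}d\xi$. This is a contraction from $\cX^{loc}$ to $\cX^{ap}$. As $L_1,L_2\to\infty$ we have $I_Lg\to g$ locally uniformly in $x$, and
$$
\|B(I_Lg,I_Lg)-I_LB(g,g)\|\to0 .
$$
For continuous $\widehat g$ with compact support the last statement is the convergence of Riemann sums, because $\cK_\xi$ is bounded and is continuous for $\xi\ne0$. The general case follows by density.

In the same way, $I_L\phi$ differs by $o(1)$ from the Riemann sum $\phi_L$ of the integral defining $\phi$. This $\phi_L$ is a periodic solution of the linearized system. Lemma \ref{leminv} iii), with $\widetilde w=I_Lw$, gives a solution $w_L=I_Lw+o(1)$ of $w_L=\phi_L+B(w_L,w_L)$. It is periodic by uniqueness, and its pressure is periodic by the choice of $S_0$. It satisfies \eqref{close} for large $L_1,L_2$, and its regularity follows as in a). \qed
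\medskip

\noindent{\bf Proof of Theorem \ref{thgen}.} For $M\in\mathbb N$ let $\mathcal A_M$ be the set of $w_0\in\mathcal V$ with $\min(t,1)\|u(t)\|_{L^\infty}>M$ for some $t\in(0,T^*)$. The $L^\infty$-norm is weakly lower semicontinuous on $\mathcal V$. By continuous dependence on the data, $\mathcal A_M$ is therefore open.

To prove density let $w_0\notin\mathcal A_M$, so that its solution $w$ is global. By Example \ref{expois} there is a strong solution $\widetilde w$ on some interval $[0,T]$, $T\geq 1$, with $\widetilde w(0)$ as small in $\mathcal V$ as we like and $\|\widetilde u(T)\|_{L^\infty}>M$. Let $\widetilde w_y$ be its translate by $y\in\R^2$. The residual of $w+\widetilde w_y$ is
$$
(u\cdot\nabla)\widetilde w_y+(\widetilde u_y\cdot\nabla)w .
$$
It tends to zero in $L^2((0,T),L^2)$ as $|y|\to\infty$. Indeed, this bilinear expression is continuous in the norm of $\mathcal Z$, and it vanishes for large $|y|$ once $w$ and $\widetilde w$ are cut off in $x$.

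Hence the solution with the initial condition $w_0+\widetilde w_y(0)$ exists on $[0,T]$ for large $|y|$. Its value at $T$, translated by $-y$, converges weakly to $\widetilde w(T)$. So $w_0+\widetilde w_y(0)\in\mathcal A_M$ for large $|y|$.

By Baire's theorem $\bigcap_M\mathcal A_M$ is a dense $G_\delta$-set. By smoothing, $t\|u(t)\|_{L^\infty}$ is bounded on $(0,T]$ for every $T<T^*$, and so on this set $\limsup_{t\to T^*}\|u(t)\|_{L^\infty}=\infty$. \qed

\section{Discussion}\label{secdisc}

\begin{remark}
In a three-dimensional layer the Stokes operator does not generate an analytic semigroup on bounded functions, cf. \cite{BB17}. This reflects the discontinuity \eqref{beta1}. That linear fact also holds for $\Ra<\Ra_c$, where solutions which start small in $H^2$ remain small, and so it does not imply our results. The solutions of Theorem \ref{thmain} start arbitrarily small in every $H^m$, and their mean flow is generated by the nonlinear terms.
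\end{remark}

\begin{remark}
Both horizontal directions and the inertia of the fluid are used. With one unbounded direction the flux is constant along the domain, and for $\Pra=\infty$ there is no Reynolds stress. We make no statement about stress-free plates, for which the mean flow is undamped.
\end{remark}

\begin{remark}
We do not decide whether singularities form: Theorem \ref{thgen} allows both $T^*<\infty$ and $T^*=\infty$. It does show that global existence near onset cannot be obtained from a uniform a priori bound as in \cite{Sc99}. Our argument gives no useful estimate of $L_0$. The fast flow occupies a tiny part of the perturbed region, so there is no conflict with the averaged bounds of \cite{DC96} or with experiments in cells of moderate size.
\end{remark}

\appendix

\section{The linear theory}\label{appA}

\subsection{Proof of Lemma \ref{lemspec}}

The component $b$ contributes only negative eigenvalues to $L_\xi$, and the other eigenvalues are those of \eqref{evp}. We may take $(W,\Theta)$ even or odd. Its expansion in $\sin j\pi z$ then contains only odd or only even $j$, respectively. Let $\widehat W_j$ be the coefficients of $W$ and let $a_j=\tau+j^2\pi^2$. For $\lambda>-\kappa a_1$ integration by parts gives
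\begin{equation}\label{sine}
\Delta_j\widehat W_j=-4\pi jW''(0),\qquad\Delta_j=a_j(a_j+\lambda)-\frac{\rho^2\tau}{\kappa a_j+\lambda}.
\end{equation}
On $\lambda>-\kappa a_j$ the function $\Delta_j$ has a positive derivative and exactly one zero $\ell_j$. We have $\ell_1>\ell_2>\ldots$ and
\begin{equation}\label{ell}
0<\ell_j+\min(1,\kappa)a_j\le\rho\,(\tau/a_j)^{1/2}.
\end{equation}

1) On $J=(\max(\ell_3,-\kappa a_1),\ell_1)$ the function $\Sigma(\lambda)=\sum_{j\,\mathrm{odd}}j^2/\Delta_j$ has a negative derivative. It is positive near the left end of $J$ and tends to $-\infty$ at the right end. Let $\lambda(\tau)$ be its zero, which is analytic by the implicit function theorem. For odd $j\ge3$ the numbers $p_j=-j^2\Delta_1/\Delta_j$ are positive and have the sum $1$. We set
$$
W_\tau=\sin\pi z-\sum_{j\ge3\ \mathrm{odd}}\frac{p_j}j\sin j\pi z,\qquad\Theta_\tau=\rho(\kappa A+\lambda)^{-1}W_\tau ,
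$$
where the inverse is taken with Dirichlet conditions.

Since $p_j=\cO(j^{-2})$, locally uniformly for complex $\tau$, these functions are analytic with values in $H^3$. They satisfy the boundary conditions because $\sum p_j=1$. They satisfy the differential equations because $\sum_{j\,\mathrm{odd}}j\sin j\pi z=0$ as a distribution on $(0,1)$. In particular they are smooth.

From $|\sin j\pi z|<j\sin\pi z$ we get $W_\tau>0$. From \eqref{sine} we get $W_\tau''(0)=-\Delta_1/(4\pi)>0$. Moreover $|W_\tau'|\le2\pi$ and $\int_0^1W_\tau'W_{\tilde\tau}'\,dz=\frac{\pi^2}2(1+\sum p_j\widetilde p_j)$. This proves ii). The behavior of $\lambda(\tau)$ for small and large $\tau$ follows from \eqref{ell}.

2) Let $\widetilde\lambda>0$ be any eigenvalue. By \eqref{sine} and $W'(0)=0$, an even eigenfunction with $\widetilde\lambda>\lambda(\tau)$ would have $W''(0)\ne0$, $\widetilde\lambda\ne\ell_1$ and $\Sigma(\widetilde\lambda)=0$. This is impossible, since $\Sigma<0$ on $(\lambda(\tau),\ell_1)$ and $\Sigma>0$ on $(\ell_1,\infty)$.

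For an odd eigenfunction the same argument gives $\widetilde\lambda<\ell_2$. In that case $\ell_2>0$, and so $\ell_2\in J$. At $\lambda=\ell_2$ we have
$$
\Delta_j=(j^2-4)\pi^2h_j,\qquad h_j=a_j+a_2+\lambda+\frac{\kappa a_2(a_2+\lambda)}{\kappa a_j+\lambda},\qquad h_3\le\tfrac{13}5h_1 .
$$
Thus $\pi^2\Sigma(\ell_2)\ge-\frac1{3h_1}+\frac9{5h_3}>0$, and $\lambda(\tau)>\ell_2>\widetilde\lambda$. \qed

\subsection{Proof of Lemma \ref{lemK}}

Let $S$ be any of the semigroups, and let $\|\cdot\|$ be the norm of $L^2(0,1)$. We have $\|w'\|^2+r^2\|w\|^2\le C(\mathfrak a_r(w)+\rho\|w\|^2)$. So the spectral theorem gives
$$
\|\partial_zS(t)\|+r\|S(t)\|\le C(1+t^{-1/2})e^{\Lambda t}.
$$
By duality the same bound holds for $S(t)\dv_{rn}$. Using $S(t)=S(t/2)^2$ and $\|f\|^2_{L^\infty}\le2\|f\|\|f'\|$ we obtain
$$
\|S(t)\dv_{rn}F\|_{L^\infty}\le C(1+t^{-3/4})e^{\Lambda t}\|F\| .
$$
Multiplying by $e^{-\alpha t}$ and integrating gives the bound $C\alpha^{-1/4}$, since $\alpha-\Lambda\ge\alpha/4$.

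In the coordinates $(\psi,b,\theta)\in H^2_0\times H^1_0\times H^1_0$ the form $\mathfrak a_r(w)+\mu\|w\|^2$ is a polynomial in $(r,\mu)$. It is coercive for $\mu>\Lambda$, also at $r=0$. Hence $R=R_{r,n}(\mu):H^{-1}\to H^1_0$ is analytic in $(r,n,\mu)$. We can write $S_{r,n}(t)=Rf_t(R)R$, where $f_t(y)=y^{-2}e^{t(\mu-1/y)}$ extends continuously to $y=0$. So $S_{r,n}(t):H^{-1}\to H^1_0$ is norm continuous in $(r,n)$ for $t>0$. The continuity of $\cK_{r,n}$ follows by dominated convergence.

The fields $\cK_0F$ and $\cK_{0,n}F$ differ only in the component $U=n\cdot u_h$. Put $f=n\cdot F_3$. For $\cK_0$ this component solves $\partial_tU=U''-f'$. For $\cK_{0,n}$ a function of $t$ is added to the right-hand side so that $\int_0^1U\,dz=0$. The difference of the two solutions defines $\beta f$. For the forcing $e^{\mu t}f(z)$ this difference is a multiple of $V_\mu$, and the first solution has the flux
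$$
-e^{\mu t}\int_0^1v_\mu f'\,dz=e^{\mu t}\int_0^1v_\mu'f\,dz .
$$
This gives \eqref{beta2}. \qed

\section{Proof of the approximation theorem \ref{thapp}}\label{appB}

Let $\phi$, $a$, $\Psi=(u,\theta)$ and $\widetilde V$ be as in Definition \ref{defsucc}. Consider a smooth function $H(X,Y)\in\cX_\alpha^{ap}$ which equals an $x$-independent $H_0$ for large $|X|$. It has an expansion
$$
H=H_0+\sum_{k\in\R^2}\sum_{m\in\Z^2}\int_{\R^2}\widehat H(k,m,\Xi)e^{i(k\cdot x+m\cdot Y+\Xi\cdot X)}d\Xi,\qquad\sum_{k,m}\int\|\widehat H\|_\alpha\,d\Xi<\infty .
$$
Let $J_\eta H$ be the field obtained by inserting \eqref{scales}. The mode $(k,m,\Xi)$ then has the wave vector $k+\xi_\eta$, where
$$
\xi_\eta=(\eta^2m_1+\eta^4\Xi_1,\ \eta m_2+\eta^3\Xi_2).
$$
We have $J_\eta H\in H_0+\cX_\alpha^{loc}$, with a norm bounded independently of $\eta$. We set $A_\eta=J_\eta\Psi$. All $o(1)$-terms below refer to $\eta\to0$ and the norm of $\cX$.

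i) {\it The residual.} Take $H=u\otimes\Psi$ and $\alpha=2\sigma$. Then $B(A_\eta,A_\eta)$ is obtained from $J_\eta H$ by applying $\cK_{k+\xi_\eta}$ to each mode. By Lemma \ref{lemK}, for $\Xi_2\ne0$,
$$
\cK_{k+\xi_\eta}\to\left\{\begin{array}{ll}\cK_k,&k\ne0,\\ \cK_{0,e_1},&k=0,\ m_2=0,\ m_1\ne0,\\ \cK_{0,e_2},&\textrm{otherwise.}\end{array}\right.
$$
By dominated convergence, replacing the symbols by their limits causes an error $o(1)$.

Next we use \eqref{beta1}. By uniqueness in \eqref{mf1}, $\Psi(X,Y)$ has the reflection symmetry of $\phi$. Hence $\langle u_3u_2\rangle_x=0$, and $\cK_{0,e_2}$ may be replaced by $\cK_0$. The additional terms from $\cK_{0,e_1}$ add up to $\langle F\rangle_{Y_2}-\langle F\rangle_{Y_1,Y_2}$, which equals $\widetilde V-V$ by \eqref{mf2}. With \eqref{mf1} we conclude
$$
B(A_\eta,A_\eta)=J_\eta\big(B(\Psi,\Psi)+\widetilde V-V\big)+o(1)=A_\eta-V-J_\eta(a\phi)+o(1).
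$$

ii) {\it The wave packet.} Let $\zeta$ be a real continuous function with compact support in $\cU$, with $\zeta(-\xi)=\zeta(\xi)$, which equals $1$ at the wave vectors of $\phi$. The map $\xi\mapsto\zeta(\xi)e^{\lambda_\xi t}\varphi_\xi$ is bounded and continuous with values in $E_\sigma$. In each mode of $J_\eta(a\phi)$ we replace its value at $k$ by its value at $k+\xi_\eta$. This gives a wave packet $\phi_\eta$, and $\phi_\eta=J_\eta(a\phi)+o(1)$ by dominated convergence. Thus
\begin{equation}\label{Aeta}
A_\eta=V+\phi_\eta+B(A_\eta,A_\eta)+o(1).
\end{equation}

iii) {\it Nesting.} Since $\Psi(0,0)=V'$, we have
$$
A_\eta-V'=\sum_{k,m}\int\widehat\Psi(k,m,\Xi)e^{ik\cdot x}(e^{i\xi_\eta\cdot x}-1)\,d\Xi .
$$
So $A_\eta(x)\to V'$ in $E_\sigma$, locally uniformly in $x$. Moreover, for fixed $g\in\cX^{loc}$,
\begin{equation}\label{cross}
\|B(A_\eta-V',g)\|\le C\sum_{k,m}\int\|\widehat\Psi(k,m,\Xi)\|_\sigma\,\|\widehat g(\cdot-\xi_\eta)-\widehat g\|_{L^1(\R^2,E_\sigma)}\,d\Xi\to0 .
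\end{equation}

Let $R,\delta>0$. Since $V'\rightsquigarrow V_*$, there are a wave packet $\phi'$ and a $g\in\cX^{loc}$ with
$$
g=\phi'+2B(V',g)+B(g,g),\qquad\|V'+g(x)-V_*\|_\sigma\le\delta/2\quad(|x|\le R).
$$
By \eqref{Aeta} and \eqref{cross}, the bounded family $\widetilde w=A_\eta+g$ satisfies
$$
\widetilde w=V+\phi_\eta+\phi'+B(\widetilde w,\widetilde w)+o(1).
$$
Lemma \ref{leminv} iii) gives an exact solution $w=\widetilde w+o(1)$. Its $\cX^{ap}$-component solves $w^{ap}=V+B(w^{ap},w^{ap})$ and therefore equals $V$. For small $\eta$ we have $\|w(x)-V_*\|_\sigma\le\delta$ on $|x|\le R$. \qed

\section{Proof of Theorem \ref{thflux}}\label{appC}

The flux at fourth order is a sum of many terms, which we do not evaluate. Instead we show that, as a function of the wave vectors, it has a pole with a nonzero residue.

\subsection{Reduction to a quartet}

Let $k_1,\ldots,k_4\in\cU$ have the sum zero. For nonempty $I\subsetneq\{1,2,3,4\}$ put $k_I=\sum_{j\in I}k_j$ and $\lambda_I=\sum_{j\in I}\lambda_{k_j}$, and assume $k_I\ne0$. We define $w^{\{j\}}=\varphi_{k_j}$ and, for $|I|\ge2$,
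$$
w^I=-R_{k_I}(\lambda_I)\sum_{\emptyset\ne J\subsetneq I}\dv_{k_I}(u^J\otimes w^{I\setminus J}).
$$
The resolvents exist because $\lambda_I>2\sigma>\Lambda$. With $\mu=\sum_j\lambda_{k_j}$ we set
$$
\mathbf C(k_1,\ldots,k_4)=\int_0^1v_\mu'\sum_Iu_3^I\,u_h^{I^c}\,dz\in\C^2 .
$$
We expand the solution of $w=\sum_kc_ke^{\lambda_kt+ik\cdot x}\varphi_k+B(w,w)$ in the coefficients $c_k$, regarded as independent complex variables. The monomial $\prod_{j\in I}c_{k_j}$ has the coefficient $e^{\lambda_It+ik_I\cdot x}w^I$. By \eqref{beta2}, the coefficient of $c_{k_1}\cdots c_{k_4}$ in $\beta\langle u_3u_h\rangle_x$ is $-\mathbf CV_\mu/Q_\mu$.

\begin{lemma}\label{lemC}
The function $\mathbf C$ does not vanish identically.
\end{lemma}

We first deduce Theorem \ref{thflux}. After a rotation the first component $\mathbf C_1$ is nonzero. By continuity we may also assume that the six coordinates of $k_1,k_2,k_3$ are rationally independent. Let $k_j^*$ be the mirror image of $k_j$ under $\xi_2\mapsto-\xi_2$. Then $k_1,k_2,k_3,k_1^*,k_2^*,k_3^*$ are independent over $\Z$. Let $\phi$ be the pattern with the sixteen wave vectors $\pm k_j,\pm k_j^*$, where $c_{\pm k_1}=c_{\pm k_1^*}=\pm i$ and all other coefficients equal $1$.

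Only monomials whose wave vectors add up to zero contribute to $\langle u_3u_h\rangle_x$. Up to order four these come from unions of pairs $\{k,-k\}$ and from the four quartets $\pm\{k_j\}$, $\pm\{k_j^*\}$. A union of pairs is invariant under the rotation by $\pi$, which reverses $\langle u_3u_h\rangle_x$. So its contribution is zero. By the same rotation $\mathbf C(-k_1,\ldots,-k_4)=-\mathbf C(k_1,\ldots,k_4)$, and the reflection preserves $\mathbf C_1$. Hence the theorem holds with $c_0=-4i\mathbf C_1/Q_\mu\ne0$. It remains to prove Lemma \ref{lemC}.

\subsection{The resolvent for long waves}

\begin{lemma}\label{lemres}
For $\mu>\Lambda$, small $q\in\R^2\setminus\{0\}$ and $f=(f_h,f_3,f_\theta)\in L^2(0,1)^4$ we have
$$
R_q(\mu)f=R^{reg}_q(\mu)f+\frac{v_\mu\,q^\perp}{Q_\mu\,q\cdot q}\int_0^1v_\mu\,q^\perp\cdot f_h\,dz .
$$
Here $R_q^{reg}(\mu):L^2\to H^1_0$ is analytic in $(q,\mu)$, also at $q=0$, and the component $u_3$ of $R_0^{reg}(\mu)f$ vanishes.
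\end{lemma}
\noindent{\bf Proof.} With $q=rn$ and $A=r^2-\partial_z^2$ the resolvent equations read
\begin{gather*}
(A+\mu)b=n^\perp\cdot f_h,\\
A(A+\mu)\psi-ir\rho\theta=-n\cdot f_h'+irf_3,\qquad(\kappa A+\mu)\theta+ir\rho\psi=f_\theta .
\end{gather*}
The solution is analytic in $r$ near $0$. The last two equations are invariant under a simultaneous change of sign of $r$, $\psi$ and $n\cdot f_h$. Hence
$$
\psi=T_0(n\cdot f_h)+rT_1(f_3,f_\theta),\qquad\theta=rT_2(n\cdot f_h)+T_3(f_3,f_\theta),
$$
with operators $T_j$ analytic in $(r^2,\mu)$. So $\theta$ and $u_3=-ir\psi$ are analytic in $q$, and $u_3=0$ at $q=0$. Furthermore,
$$
u_h=\partial_zT_0f_h+q\,\partial_zT_1(f_3,f_\theta)+n^\perp\big[(A+\mu)^{-1}-\partial_zT_0\big](n^\perp\cdot f_h).
$$
At $r=0$ the function $U=\partial_zT_0g$ has mean zero and solves $\mu U-U''=g+\textrm{const}$. So at $r=0$ the bracket is the map $g\mapsto Q_\mu^{-1}v_\mu\int_0^1v_\mu g\,dz$. The rest of the bracket is divisible by $r^2$, and $r^2n^\perp\otimes n^\perp=q^\perp\otimes q^\perp$ is analytic. \qed

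\subsection{The mean flow driven by two modes}

Let $q=k_1+k_2$, $\tau_j=|k_j|^2$ and $W_j=W_{\tau_j}$. The horizontal part of the forcing in $w^{\{1,2\}}=R_q(\lambda_{\{1,2\}})f$ is
$$
f_h=i\frac{k_1\cdot k_2}{\tau_1\tau_2}W_1'W_2'\,q-\frac i{\tau_1}W_2W_1''\,k_1-\frac i{\tau_2}W_1W_2''\,k_2 .
$$
Since $k_2\cdot q^\perp=-k_1\cdot q^\perp$, we obtain with $\mu=\lambda(\tau_1)+\lambda(\tau_2)$ that
\begin{equation}\label{Gamma}
\int_0^1v_\mu\,q^\perp\cdot f_h\,dz=-i(k_1\cdot q^\perp)\Gamma(\tau_1,\tau_2),\qquad\Gamma=\int_0^1v_\mu\Big(\frac{W_2W_1''}{\tau_1}-\frac{W_1W_2''}{\tau_2}\Big)dz .
\end{equation}

\begin{lemma}\label{lemGamma}
For fixed $\tau_1$ the function $\Gamma(\tau_1,\cdot)$ does not vanish on any interval.
\end{lemma}
\noindent{\bf Proof.} By Lemma \ref{lemspec} this function is meromorphic along $(0,\infty)$, so it suffices to find one nonzero value. For every large integer $j$ there is a $\tau_2\ge j^2/C$ with $\mu=-(2\pi j)^2$. There $\mu v_\mu=1-\cos2\pi jz$, and
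\begin{eqnarray*}
\mu\Gamma&=&-\frac1{\tau_1}\int_0^1W_1'W_2'\,dz-\frac1{\tau_1}\int_0^1W_2W_1''\cos2\pi jz\,dz\\
&&+\frac1{\tau_2}\int_0^1\big((1-\cos2\pi jz)W_1\big)'W_2'\,dz .
\end{eqnarray*}
Since $|W_2'|\le2\pi$, the last two terms are $\cO(1/j)$. The first term is at most $-\pi^2/(2\tau_1)$. \qed

\subsection{The response of rolls to a mean flow}

Fix $l\in\cU$, and put $r=|l|$, $\lambda=\lambda_l$ and $(W,\Theta)=(W_{r^2},\Theta_{r^2})$. For $\mu>\Lambda$ write $v=v_\mu$ and $\widetilde v=v_{\mu+2\lambda}$. The interaction of the flow $ve$, $e\in\R^2$, with the modes $\varphi_{\pm l}$ produces the flux
\begin{gather*}
\mathbf E(l,\mu)e=2\,\textrm{Re}\int_0^1\widetilde v'\Big(Wu_h-\frac{il}{r^2}W'u_3\Big)dz,\\
(u,\theta)=-R_l(\mu+\lambda)\big[i(l\cdot e)v\varphi_l+Wv'e\big].
\end{gather*}
The matrix $\mathbf E$ is analytic in $\mu$. By reflection symmetry it is diagonal in the basis $l,l^\perp$. We call its eigenvalues $E_\parallel$ and $E_\perp$.

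\begin{lemma}\label{lemE}
With $c=W''(0)/2>0$ we have $\mu^{9/2}\,\mathrm{tr}\,\mathbf E(l,\mu)\to\frac54c^2$ as $\mu\to\infty$.
\end{lemma}
\noindent{\bf Proof.} Put $\varepsilon=\mu^{-1/2}$ and $\widehat v=v-1/\mu$. On $(0,1/2)$ we use the variable $y=z/\varepsilon$. To leading order
$$
\widehat v\sim-\varepsilon^2e^{-y},\qquad v'\sim\widetilde v'\sim\varepsilon e^{-y},\qquad W\sim c\varepsilon^2y^2,\qquad W'\sim2c\varepsilon y .
$$
For the products below, $\sim$ means convergence in $L^2(dy)$ after division by the displayed power of $\varepsilon$. This holds by dominated convergence, and it carries over to the solutions of the rescaled Dirichlet problems. The upper half of the layer gives the same contributions as the lower half. We use $\int_0^\infty y^je^{-2y}dy=j!/2^{j+1}$.

i) For a unit vector $e\perp l$ we have $(u,\theta)=Ue$, where $(\mu+\lambda+r^2-\partial_z^2)U=-Wv'$. Hence
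$$
U\sim-c\varepsilon^5\Big(\frac{y^3}6+\frac{y^2}4+\frac y4\Big)e^{-y},
$$
and
$$
\varepsilon^{-9}E_\perp\to-4c^2\int_0^\infty y^2\Big(\frac{y^3}6+\frac{y^2}4+\frac y4\Big)e^{-2y}dy=-\frac{19}8c^2 .
$$

ii) For $e=l/r$ we have $u=(\psi'e,-ir\psi)$ and $E_\parallel=2\,\textrm{Re}\int_0^1\widetilde v'(W\psi'-W'\psi)\,dz$. The constant part $1/\mu$ of $v$ gives $\psi=W/\mu^2$, which does not contribute. So we may replace the forcing by
$$
(fe,\ -ir\widehat vW,\ -ir\widehat v\Theta),\qquad f=\widehat vW'-Wv'\sim-c\varepsilon^3(y^2+2y)e^{-y}.
$$
Integration by parts gives $E_\parallel=2\,\textrm{Re}\int_0^1g\psi'\,dz$, where
$$
g=W\widetilde v'-\int_z^{1/2}\widetilde v'W'\,dz\sim c\varepsilon^3(y^2-2y-2)e^{-y}.
$$

We approximate the solution by $w_0=(U_0e,-ir\psi_0,\theta_0)$, where, with Dirichlet conditions,
$$
(\mu-\partial_z^2)U_0=f,\qquad\psi_0=\int_0^zU_0\,dz,\qquad(\mu-\kappa\partial_z^2)\theta_0=-ir\widehat v\Theta .
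$$
Since $f$ is odd, so is $U_0$. Hence $\psi_0\in H^2_0$, and $w_0$ lies in the domain of $L_l$. In $L^2(0,1)$ we have
$$
f,\,g,\,\widehat v\Theta=\cO(\varepsilon^{7/2}),\qquad\widehat vW,\,U_0'=\cO(\varepsilon^{9/2}),\qquad U_0,\,\theta_0=\cO(\varepsilon^{11/2}).
$$
Moreover $\|\psi_0\|_{L^\infty}\le\|U_0\|_{L^1}\le\varepsilon^2\|f\|_{L^1}=\cO(\varepsilon^6)$. So the residual of $w_0$ in the resolvent equation is $\cO(\varepsilon^4)$ in $L^2$, the largest term being $\mu\psi_0$. Since $\|R_l(\mu+\lambda)\|=\cO(\varepsilon^2)$ in $L^2$, we obtain $\psi'=U_0+\cO(\varepsilon^6)$. Replacing $\psi'$ by $U_0$ therefore changes $E_\parallel$ by $\cO(\varepsilon^{19/2})$. Finally,
$$
U_0\sim-c\varepsilon^5\Big(\frac{y^3}6+\frac{3y^2}4+\frac{3y}4\Big)e^{-y},
$$
and so
$$
\varepsilon^{-9}E_\parallel\to4c^2\int_0^\infty(2+2y-y^2)\Big(\frac{y^3}6+\frac{3y^2}4+\frac{3y}4\Big)e^{-2y}dy=\frac{29}8c^2 .
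$$
Adding i) and ii) proves the lemma. \qed

\subsection{Proof of Lemma \ref{lemC}}

Let $J$ be an open interval on which $\lambda(\tau)>\sigma$. By analyticity and Lemma \ref{lemGamma} there are an integer $m\geq 0$ and an analytic function $\gamma\not\equiv0$ on $J$ such that
$$
\Gamma(\tau+h,\tau-h)=\gamma(\tau)h^m+\cO(h^{m+1})\qquad(\tau\in J).
$$
Fix $l$ with $|l|^2\in J$. The function $\lambda(\tau)$ is analytic and not constant. So by Lemma \ref{lemE} we can choose $|k|\ne|l|$, with $|k|^2\in J$, such that
$$
N(k,l)=\gamma(|k|^2)\,Q_{2\lambda_k}^{-1}\,\mathrm{tr}\,\mathbf E(l,2\lambda_k)\ne0 .
$$
This number depends only on $|k|$ and $|l|$. For small $q\ne0$ we consider the quartet
$$
k_1=k+q/2,\qquad k_2=-k+q/2,\qquad k_3=l-q/2,\qquad k_4=-l-q/2 .
$$

The only small sums are $k_{\{1,2\}}=q$ and $k_{\{3,4\}}=-q$. All other resolvents in the definition of $\mathbf C$ are analytic at $q=0$. By Lemma \ref{lemres} and \eqref{Gamma},
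$$
w^{\{1,2\}}=\textrm{analytic}+\frac{g_{12}(q)}{q\cdot q}\,v_{\lambda_{\{1,2\}}}q^\perp,\qquad g_{12}(q)=-i(k\cdot q^\perp)\frac{\Gamma(\tau_1,\tau_2)}{Q_{\lambda_{\{1,2\}}}} .
$$
The same formula holds for $w^{\{3,4\}}$, with $l,\tau_3,\tau_4$ in place of $k,\tau_1,\tau_2$.

The vector $\mathbf C$ is affine in each of $w^{\{1,2\}}$ and $w^{\{3,4\}}$. The only terms containing both are $u_3^{\{1,2\}}u_h^{\{3,4\}}+u_3^{\{3,4\}}u_h^{\{1,2\}}$. The singular parts are horizontal, so their product does not occur. Hence
\begin{equation}\label{pole}
\mathbf C=\mathbf C^{reg}(q)+\frac1{q\cdot q}\big(g_{12}(q)\mathbf E_{34}(q)+g_{34}(q)\mathbf E_{12}(q)\big)q^\perp ,
\end{equation}
where the vector $\mathbf C^{reg}$ and the matrices $\mathbf E_{12},\mathbf E_{34}$ are analytic at $q=0$.

At $q=0$ the component $u_3^{\{3,4\}}$ vanishes by Lemma \ref{lemres}. So there the singular part of $w^{\{1,2\}}$ enters only through $w^{\{1,2,3\}}$ and $w^{\{1,2,4\}}$. These two contributions give $\mathbf E_{34}(0)=\mathbf E(l,2\lambda_k)$. Likewise $\mathbf E_{12}(0)=\mathbf E(k,2\lambda_l)$.

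Suppose that $\mathbf C\equiv0$. We multiply \eqref{pole} by $q\cdot q$ and continue the resulting identity to small complex $q$. Then we insert $q=\zeta\omega$, with $\omega=(1,i)$ and $\zeta\in\C$. For these $q$ we have
$$
q\cdot q=0,\qquad q^\perp=-iq,\qquad\tau_{1,2}=|k|^2\pm k\cdot q,\qquad\tau_{3,4}=|l|^2\mp l\cdot q .
$$
We take the product with $\overline\omega=(1,-i)$ and use $\overline\omega\cdot\mathbf E\omega=\mathrm{tr}\,\mathbf E$ for symmetric $\mathbf E$. The coefficient of $\zeta^{m+2}$ gives
$$
(k\cdot\omega)^{m+1}N(k,l)+(-1)^m(l\cdot\omega)^{m+1}N(l,k)=0 .
$$
Rotating $k$ by an angle $\alpha$ multiplies the first term by $e^{i(m+1)\alpha}$ and leaves the second unchanged. Hence $N(k,l)=0$, contrary to the choice of $|k|$. This proves Lemma \ref{lemC}, and with it Theorem \ref{thflux}. \qed

\end{document}
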